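\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Om}{\Omega}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Embeddings into balls and inner functions]{Embeddings into balls and inner functions on convex domains of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded convex domain in $\C^2$ with no analytic disc in its boundary embeds properly into a ball, continuously up to the boundary, and carries nonconstant inner functions. No smoothness and no type condition is assumed. Both conclusions fail in $\C^n$ for every $n\ge3$, even for strictly convex domains with smooth boundary.
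\\[2mm] {\it Mathematics Subject Classification (2020)}: 32H35, 32A40, 32F17, 32T27.
\\[1mm] {\it Key words and phrases}: convex domain; infinite type; proper holomorphic embedding; inner function; support function.
\end{abstract}

\maketitle\tableofcontents

\section{Introduction}

Let $\Om$ be a bounded convex domain in $\C^n$, $n\ge2$, and let $\sigma$ be the surface measure on $b\Om$. We call $\Om$ \emph{strictly convex} if $b\Om$ contains no line segment. The curvature of such a boundary may vanish to infinite order on a set of positive measure. We denote by $\DD$ the union of the analytic discs in $b\Om$, that is, of the images of nonconstant holomorphic maps from the open unit disc into $b\Om$. A bounded holomorphic map $F$ on $\Om$ has nontangential limits $F^*$ almost everywhere, and a scalar $F$ is \emph{inner} if $|F^*|=1$ almost everywhere.

This paper concerns two questions. If $b\Om$ contains no analytic disc, does $\Om$ admit a proper holomorphic map into some unit ball $\B^N$? Does it carry a nonconstant inner function?\\

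Questions of this kind have been studied since inner functions were found in the ball \cite{Al82}, \cite{HS82}, \cite{Lo82}; see the survey \cite{Fo93}. Existence is known for
\begin{enumerate}
\item[$\bullet$] inner functions on smooth bounded pseudoconvex domains which are strongly pseudoconvex almost everywhere (see \cite{Al84}, \cite{Lo84}, and also \cite{Mi11}),
\item[$\bullet$] proper maps into balls from strongly pseudoconvex domains (see \cite{Fo86}, \cite{Lo85}),
\item[$\bullet$] proper maps into balls from pseudoconvex domains in $\C^2$ with real-analytic boundary (see \cite{NS90}).
\end{enumerate}
The result closest to ours is the following.

\begin{theorem}[Forstneri\v c, L\o w]\label{FL}
A bounded strongly pseudoconvex domain in $\C^n$ with $C^2$ boundary embeds properly and holomorphically into $\B^N$ for some $N$.
\end{theorem}

On the other hand, Sibony \cite{Si86} found a smooth bounded pseudoconvex domain which has no proper holomorphic embedding into a bounded convex domain. That example cannot be convex. The positive results add up many peak functions with controlled overlap (for peak functions in finite type, see \cite{No08}, \cite{PF26}). On a strictly convex domain every boundary point is a peak point, but to our knowledge neither question has been decided for such domains in general.\\

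We answer both questions in every dimension. We write $A(\Om)$ for the holomorphic functions which are continuous on $\bar\Om$, and $\OO(\bar\Om)$ for those holomorphic near $\bar\Om$. The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. In dimension two the answers are positive.

\begin{theorem}\label{t1}
Let $\Om$ be a bounded convex domain in $\C^2$, and let $\psi$ be a positive continuous function on $b\Om$.

(i) If $\DD=\emptyset$, there is $F\in A(\Om)^N$ with $|F|=\psi$ on $b\Om$, where $N$ depends only on $\Om$. Moreover, $\Om$ has a proper holomorphic embedding into a ball which extends to a continuous injection of $\bar\Om$ if and only if $\DD=\emptyset$.

(ii) If $\sigma(\DD)=0$, there is a nonconstant bounded holomorphic function $F$ on $\Om$ with $|F^*|=\psi$ almost everywhere. In particular, $\Om$ carries a nonconstant inner function.
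\end{theorem}

In all higher dimensions the answers are negative.

\begin{theorem}\label{t2}
For every $n\ge3$ there are a bounded strictly convex domain $\Om\subset\C^n$ with $C^\infty$ boundary and a compact set $\Sigma\subset b\Om$ with $\sigma(\Sigma)>0$ such that
$$|F^*|<1\quad\text{almost everywhere on }\Sigma$$
for every $N$ and every holomorphic map $F:\Om\to\B^N$. Consequently,

(i) there is no proper holomorphic map from $\Om$ into a ball, a polydisc, or a bounded strongly pseudoconvex domain with $C^2$ boundary, of any dimension;

(ii) every inner function on $\Om$ is constant.
\end{theorem}

\begin{example}
Let $\chi:\R\to[0,\infty)$ be strictly convex with $\chi(0)=0$. Theorem \ref{t1} applies to
$$\Om=\{\chi(\Re z_1)+\chi(\Im z_1)+\chi(\Re z_2)+\chi(\Im z_2)<1\}.$$
Possible choices include:
\begin{enumerate}
\item $\chi(t)=\exp(-1/|t|^\alpha)$ near $0$, with any $\alpha>0$;
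\item $\chi$ smooth, with $\chi''=0$ on a Cantor set of positive measure;
\item $\chi$ with a dense set of corners.
\end{enumerate}
\end{example}

\begin{remark}
We do not try to minimize $N$, and we do not claim that $\sigma(\DD)=0$ is necessary in Theorem \ref{t1}.(ii). Some hypothesis on the discs is needed. On the bidisc, a function which is inner with respect to $\sigma$ is constant on almost every boundary disc, hence constant.
\end{remark}

\begin{remark}
The new step in Theorem \ref{t1} is Lemma \ref{key}, which localizes holomorphic functions to Euclidean balls with uniform constants. Its proof uses pairs of support functions, as in \cite{Fr91}, and an exponential damping factor modelled on Jones's interpolation formula \cite{Jo83}. The iterations which follow it are those of L\o w and Forstneri\v c for (i), and of Aleksandrov \cite{Al84} for (ii). The domain in Theorem \ref{t2} looks like a tube over a cone at every small scale. The estimate for such tubes, given in Section 5, combines a Carleman formula \cite{Ai93} with the Fourier argument used in velocity averaging \cite{GLPS88}.
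\end{remark}

\section{Preliminaries}

In this section we compare the support functions of a convex domain in $\C^2$ at nearby points. After a translation and a dilation,
$$B(0,2r)\subset\Om\subset B(0,1).$$
Constants in Sections 2 and 3 depend only on $r$, unless stated otherwise.

Fix $p\in b\Om$ and choose unitary coordinates with $p=(0,-|p|)$. Put $e_2=(0,1)$ and
$$\rho(z)=\inf\{t\in\R: z+te_2\in\bar\Om\}\in(-\infty,+\infty].$$
This function is convex, $\rho\le0$ on $\bar\Om$, and $\rho(z+te_2)=\rho(z)-t$. If $z\in B(p,2r)$, then $z+|p|e_2\in\Om$, so $-3\le\rho(z)\le1$. Hence $\rho$ is Lipschitz on $U=B(p,r)$ with constant $L=4/r$, and $b\Om\cap U=\{\rho=0\}\cap U$.

For $q\in U$, a subgradient of $\rho$ gives a complex affine function $\ell_q$ with
\begin{equation}\label{supp}
\ell_q(q)=-\rho(q),\qquad \Re\ell_q\ge-\rho\ \text{ on }\C^2 .
\end{equation}
In particular $\Re\ell_q\ge0$ on $\bar\Om$. The gradient of $\ell_q$ has length at most $L$, and $\lambda_q=\partial\ell_q/\partial z_2$ has real part $1$. For $\zeta\in b\Om\cap U$ we write
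$$\ell_\zeta(z)=\lambda_\zeta\big(z_2-l_\zeta(z_1)\big),\qquad l_\zeta(s)=\beta_\zeta+\alpha_\zeta s .$$
Thus $1\le|\lambda_\zeta|\le L$, $|\alpha_\zeta|\le L$ and $l_\zeta(\zeta_1)=\zeta_2$.\\

Set $\kappa=1/(8L^2)$. Fix $0<\tau<r/(10L)$ and a nonempty compact set
\begin{equation}\label{X}
X\subset (b\Om\setminus\DD)\cap\bar B(p,\kappa\tau).
\end{equation}
For $\zeta\in X$ and $|s|\le\tau$, the point $(s,l_\zeta(s))$ lies in $U$. The function $s\mapsto\rho(s,l_\zeta(s))$ is convex and nonnegative, and it vanishes at $\zeta_1$. Define
$$\delta_\zeta=\max_{|s|\le\tau}\rho(s,l_\zeta(s))\le4L^2\tau .$$
Let $\Gamma$ be the boundary of the planar convex domain $\{w:(0,w)\in\Om\}$.

\begin{lemma}\label{l21}
We have $\inf_X\delta_\zeta>0$ and $\dist(\beta_\zeta,\Gamma)\le\kappa\delta_\zeta$. For $\zeta,\eta\in X$,
\begin{align}
\tau|\alpha_\zeta-\alpha_\eta|&\le L|\beta_\zeta-\beta_\eta|+\delta_\eta,\label{A1}\\
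2\tau|\alpha_\zeta-\alpha_\eta|&\le|\lambda_\zeta-\lambda_\eta|\,|\beta_\zeta-\beta_\eta|+\delta_\zeta+\delta_\eta,\label{A2}\\
\delta_\zeta&\le2L^2\big(\delta_\eta+|\beta_\zeta-\beta_\eta|\big).\label{A3}
\end{align}
\end{lemma}

\begin{proof}
If $\inf_X\delta_\zeta=0$, a limit of the lines $z_2=l_\zeta(z_1)$ contains a disc in $b\Om$ centred at a point of $X$. This contradicts \eqref{X}.

Since $|\zeta_1|\le\kappa\tau$, convexity gives $0\le\rho(0,\beta_\zeta)\le\kappa\delta_\zeta$. The point $\beta_\zeta+\rho(0,\beta_\zeta)$ lies on $\Gamma$, which proves the second claim.

By \eqref{supp}, $\Re\big(\lambda_\zeta(l_\eta(s)-l_\zeta(s))\big)\ge-\delta_\eta$ for $|s|\le\tau$. Minimizing in $s$, we get
$$\tau|\alpha_\zeta-\alpha_\eta|\le\Re\big(\lambda_\zeta(\beta_\eta-\beta_\zeta)\big)+\delta_\eta .$$
This gives \eqref{A1}. Adding the same inequality with $\zeta$ and $\eta$ exchanged gives \eqref{A2}. Finally, $\delta_\zeta\le\delta_\eta+L(|\beta_\zeta-\beta_\eta|+\tau|\alpha_\zeta-\alpha_\eta|)$, so \eqref{A3} follows from \eqref{A1}.
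\end{proof}

Choose a maximal family $\zeta^1,\dots,\zeta^J\in X$ for which the discs
$$D_j=\{w\in\C:|w-\beta_j|<2\kappa\delta_j\}$$
are pairwise disjoint. Here and below the subscript $j$ stands for $\zeta^j$. The family is finite by Lemma \ref{l21}, and we order it so that $\delta_1\le\dots\le\delta_J$. By maximality, $X$ is covered by the sets
$$X_j=\{\zeta\in X:|\beta_\zeta-\beta_j|\le2\kappa(\delta_\zeta+\delta_j)\}.$$
Put
$$d_i(z)=1+\frac{|z_1|}\tau+\frac{|z_2-l_i(z_1)|}{\delta_i},\qquad d_{ij}=1+\frac{|\beta_i-\beta_j|}{\delta_i}.$$
Since $\delta_i\lesssim\tau$ and $|\alpha_i|\le L$,
\begin{equation}\label{far}
d_i(z)\gtrsim1+|z-p|/\tau .
\end{equation}

\begin{lemma}\label{l22}
(i) $d_i(\zeta)\approx d_{ij}$ for all $i,j$ and all $\zeta\in X_j$.

(ii) $\sum_k(d_{ik}d_{ki})^{-1}\lesssim1$ for every $i$.
\end{lemma}

\begin{proof}
(i) We have $\zeta_2-l_i(\zeta_1)=(\beta_\zeta-\beta_i)+(\alpha_\zeta-\alpha_i)\zeta_1$. By \eqref{A1}, the last term has modulus at most $(|\beta_\zeta-\beta_i|+\delta_i)/8$. Therefore
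$$\delta_id_i(\zeta)\approx\delta_i+|\beta_\zeta-\beta_i| .$$
By \eqref{A3} and the choice of $\kappa$, we have $\delta_\zeta\approx\delta_j$, so $|\beta_\zeta-\beta_j|\lesssim\min(\delta_\zeta,\delta_j)$. By \eqref{A3} again, this minimum is at most a constant times each of $\delta_i+|\beta_\zeta-\beta_i|$ and $\delta_i+|\beta_j-\beta_i|$. The triangle inequality now shows that these two quantities are comparable.

(ii) The disc $D_k$ contains a disc of radius $\kappa\delta_k\le r$ centred on $\Gamma$. So $\Gamma\cap D_k$ has length at least $\kappa\delta_k$. The part of a convex curve in a disc of radius $2t$ has length at most $4\pi t$. Since the discs $D_k$ are disjoint,
$$\sum_{k\ne i,\ |\beta_k-\beta_i|\le t}\delta_k\lesssim t .$$
Also $|\beta_k-\beta_i|\ge2\kappa\delta_i$ for $k\ne i$. Summing over dyadic values of $t$ gives $\sum_{k\ne i}\delta_i\delta_k|\beta_k-\beta_i|^{-2}\lesssim1$.
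\end{proof}

\begin{lemma}\label{l23}
There are $g_i,h_i\in\OO(\bar\Om)$ such that, on $\bar\Om$,
$$\Re g_i\gtrsim d_i^{-2},\qquad d_i^{-2}\lesssim|g_ih_i|\lesssim d_i^{-1},$$
and such that $|g_i|\lesssim d_i^{-1}$ on $X$.
\end{lemma}

\begin{proof}
Take $g_i=\delta_i/(\delta_i+\ell_i)$. On $\bar\Om$ we have $\Re\ell_i\ge0$. Hence
$$\Re g_i\ge|g_i|^2,\qquad |g_i|^{-1}\approx1+|z_2-l_i(z_1)|/\delta_i ,$$
which gives the two claims about $g_i$.

Choose $q=(s,l_i(s))$ with $|s|\le\tau$ and $\rho(q)=\delta_i$, and write
$$\ell_q(z)=-\delta_i+\gamma(z_1-s)+\lambda_q\big(z_2-l_i(z_1)\big).$$
From $\Re\ell_q(\zeta^i)\ge0$ we get $2\tau|\gamma|\ge\delta_i$. Take $h_i=\tau|\gamma|/(\tau|\gamma|+\ell_q)$. Then $|h_i|^{-1}\approx1+|\ell_q|/(\tau|\gamma|)$ on $\bar\Om$, and
$$\left|\frac{|\ell_q(z)|}{\tau|\gamma|}-\frac{|z_1|}\tau\right|\le3+2L\frac{|z_2-l_i(z_1)|}{\delta_i}.$$
Thus $|g_i|^{-1}+|h_i|^{-1}\approx d_i$. Both terms are at least $1$, so the bounds for $g_ih_i$ follow.
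\end{proof}

\section{Estimates on convex domains in \texorpdfstring{$\C^2$}{C2}}

In this section we prove Theorem \ref{t1}. The functions $g_ih_i$ may pile up at one point, since the numbers $\delta_i$ can have arbitrarily many orders of magnitude. The next lemma removes this overlap.

\begin{lemma}\label{key}
There is an integer $K=K(r)$ with the following property. For $p,\tau,X$ as in \eqref{X}, there are $f_1,\dots,f_K\in\OO(\bar\Om)$ such that
$$\max_a|f_a|\ge1\ \text{ on }X,\qquad |f_a(z)|\lesssim\big(1+|z-p|/\tau\big)^{-6}\ \text{ on }\bar\Om .$$
\end{lemma}

\begin{proof}
Define
$$u_i=(g_ih_i)^5\exp\Big(-\sum_{k\le i}\frac{g_k}{d_{ik}}\Big).$$
On $X_i$ we have $d_i\approx1$ and $|g_k|\lesssim d_{ki}^{-1}$, by Lemmas \ref{l22}.(i) and \ref{l23}. So Lemma \ref{l22}.(ii) gives
\begin{equation}\label{low}
|u_i|\gtrsim1\quad\text{on }X_i .
\end{equation}
For a small constant $c>0$ put
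$$v_i(z)=d_i(z)^{-5}\exp\Big(-c\sum_{k\le i}\frac1{d_k(z)^2d_{ik}}\Big).$$
The same two lemmas give $|u_i|\lesssim v_i$ on $\bar\Om$ and $\sup_{X_j}|u_i|\lesssim v_i(\zeta^j)$. We claim that
\begin{equation}\label{up}
\sum_iv_i(z)\lesssim\big(1+|z-p|/\tau\big)^{-1}.
\end{equation}

Fix $z$ and $R\ge1$, and consider the indices with $R/2<d_i(z)\le R$. All the $\lambda_i$ lie on a segment of length $2L$. We may therefore split these indices into $O(R)$ classes, with $|\lambda_i-\lambda_k|\le1/R$ inside each class. If $k\le i$ belong to one class, then \eqref{A2} gives
\begin{align*}
|\beta_i-\beta_k|&\le|l_i(z_1)-l_k(z_1)|+|z_1|\,|\alpha_i-\alpha_k|\\
&\le2R\delta_i+R\tau|\alpha_i-\alpha_k|\le3R\delta_i+\tfrac12|\beta_i-\beta_k| .
\end{align*}
Hence $d_{ik}\le7R$. If $i$ is the $m$-th member of its class, it follows that
$$v_i(z)\le32R^{-5}\exp\big(-cm/(7R^3)\big).$$
Each class contributes $O(R^{-2})$, and all the classes together contribute $O(R^{-1})$. Summing over dyadic $R$ and using \eqref{far}, we obtain \eqref{up}.

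By \eqref{low} and \eqref{up}, after multiplying the $u_i$ by a constant we have
$$|u_j|\ge2\ \text{ on }X_j,\qquad\sum_ib_{ij}\le C_0,\quad\text{where } b_{ij}=\sup_{X_j}|u_i| .$$
Join distinct indices $i,j$ by an edge if $b_{ij}\ge1$ or $b_{ji}\ge1$. A subgraph with $m$ vertices has at most $C_0m$ edges, so it has a vertex of degree at most $2C_0$. By induction, the graph has a proper colouring with $K=\lfloor2C_0\rfloor+1$ colours.

Fix an integer $P\ge6$ with $2^P\ge C_0+1$. Let $f_a$ be the sum of $u_i^P$ over the indices of colour $a$. The upper bound follows from \eqref{up}. If $j$ has colour $a$, then $b_{ij}<1$ for every other $i$ of that colour. Hence $|f_a|\ge2^P-C_0\ge1$ on $X_j$.
\end{proof}

\begin{lemma}\label{glob}
There are constants $N_0$ and $C_1$ with the following property. Let $X\subset b\Om\setminus\DD$ be compact and let $\tau>0$ be small. Then there are finitely many $f_\nu\in\OO(\bar\Om)$ and $p_\nu\in b\Om$, with the indices $\nu$ divided into $N_0$ classes, such that

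(a) $\sum_\nu|f_\nu(z)|\,(1+|z-p_\nu|/\tau)\le C_1$ on $\bar\Om$;

(b) for each $\zeta\in X$ there is $\nu$ such that $|f_\nu(\zeta)|\ge1$, while the moduli at $\zeta$ of the other functions in its class have sum at most $1/2$.
\end{lemma}

\begin{proof}
Tile $\C^2=\R^4$ by a grid of closed cubes of diameter $\kappa\tau$, indexed by $\mathbb Z^4$. For each cube $Q$ meeting $X$, choose $p_Q\in X\cap Q$ and apply Lemma \ref{key} to $X\cap Q$. This gives functions $f_{Q,a}$, $1\le a\le K$. Property (a) holds because $\sum_{m\in\mathbb Z^4}(1+|m|)^{-5}<\infty$.

Put $(Q,a)$ and $(Q',a')$ in one class if $a=a'$ and the indices of $Q,Q'$ are congruent modulo $M$. At a point of $Q$, the other members of the class of $(Q,a)$ contribute $O(M^{-6})$. A large constant $M$ gives (b).
\end{proof}

Separating the terms with $|z-p_\nu|>\sqrt\tau$ and using (a), we see that for every continuous map $u$ on $b\Om$,
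\begin{equation}\label{freeze}
\sup_{z\in b\Om}\sum_\nu|f_\nu(z)|\,|u(z)-u(p_\nu)|\longrightarrow0\qquad(\tau\to0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}.(i)]
Assume $\DD=\emptyset$, and put $N=2N_0$ and $c_1=1/(8C_1)$. Let $F\in A(\Om)^N$, let $\varphi>0$ be continuous on $b\Om$, and let $\epsilon>0$. We first find $G\in\OO(\bar\Om)^N$ with
\begin{equation}\label{step}
c_1\varphi\le|G|\le\varphi,\qquad|\langle F,G\rangle|\le\epsilon\qquad\text{on }b\Om .
\end{equation}
Apply Lemma \ref{glob} with $X=b\Om$. Split $F$ into $N_0$ blocks $F^{(m)}$ with values in $\C^2$. For $\nu$ in the $m$-th class, choose a unit vector $w_\nu\in\C^2$ orthogonal to $F^{(m)}(p_\nu)$. Define the blocks of $G$ by
$$G^{(m)}=\frac1{2C_1}\sum_{\nu\text{ in class }m}\varphi(p_\nu)f_\nu w_\nu .$$
By (a), (b) and \eqref{freeze}, uniformly on $b\Om$ as $\tau\to0$,
$$\frac\varphi{4C_1}-o(1)\le|G|\le\frac\varphi2+o(1),\qquad\langle F,G\rangle=o(1).$$
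This proves \eqref{step}.

Start with $F_0=0$. Given $F_k$ with $|F_k|<\psi$ on $b\Om$, define $\varphi_k>0$ by $2\varphi_k^2=\psi^2-|F_k|^2$. Choose $G_k$ by \eqref{step} with $\varphi=\varphi_k$ and $\epsilon=c_1^2\min\varphi_k^2/4$, and put $F_{k+1}=F_k+G_k$. Then
$$0<\psi^2-|F_{k+1}|^2\le(2-c_1^2/2)\varphi_k^2 .$$
So $\sup\varphi_k$ decays geometrically. By the maximum principle, $F_k$ converges uniformly on $\bar\Om$. The limit $F$ satisfies $|F|=\psi$ on $b\Om$.

Taking $\psi^2=1-|z|^2/4$, we obtain a continuous injection $\Phi(z)=(z/2,F(z))$ of $\bar\Om$. It is a holomorphic immersion on $\Om$ and maps $b\Om$ into the unit sphere. By the maximum principle, it embeds $\Om$ properly into $\B^{N+2}$.

Conversely, suppose that a proper holomorphic map $\Phi$ into a ball is continuous on $\bar\Om$. It is the uniform limit of the maps $\Phi(tz)$ as $t\uparrow1$, so it is holomorphic along every disc in $b\Om$. It maps such a disc into the sphere, and is therefore constant on it. Thus injectivity on $\bar\Om$ forces $\DD=\emptyset$.
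\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}.(ii)]
Norms and inner products are now taken with respect to $\sigma$. Let $\varphi>0$ and $u_1,\dots,u_k$ be continuous on $b\Om$, and let $\epsilon>0$. We first find $g\in\OO(\bar\Om)$ with
\begin{equation}\label{step2}
|g|\le\varphi\text{ on }b\Om,\quad\|g\|_2^2\ge\frac{c_1^2}{2N_0}\|\varphi\|_2^2,\quad|\langle g,u_i\rangle|\le\epsilon,\quad|g(0)|\le\epsilon .
\end{equation}
Choose a compact $X\subset b\Om\setminus\DD$ carrying at least half of $\int\varphi^2d\sigma$, and apply Lemma \ref{glob}. For some $m$, the set $X'$ of points where (b) holds with $\nu$ in class $m$ carries at least the fraction $1/(2N_0)$ of this integral. Put
$$g=\frac1{2C_1}\sum_{\nu\text{ in class }m}\pm\,\varphi(p_\nu)f_\nu .$$
For small $\tau$ and every choice of signs, $|g|\le\varphi$ on $b\Om$ and $|g|\ge c_1\varphi$ on $X'$, as before. By (a), $g(0)\to0$ as $\tau\to0$.

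The mean of $\sum_i|\langle g,u_i\rangle|^2$ over all signs is at most $C\sum_\nu\|f_\nu\|_1^2$, with $C$ independent of $\tau$. By (a), $\sum_\nu\|f_\nu\|_1\le C_1\sigma(b\Om)$ and
$$\|f_\nu\|_1\le C_1\sigma\big(B(p_\nu,\sqrt\tau)\big)+C_1\sqrt\tau\,\sigma(b\Om).$$
So the mean tends to $0$, and some choice of signs gives \eqref{step2}.

Start with $F_0=0$ and put $F_{k+1}=F_k+g_k$. Here $g_k$ is given by \eqref{step2} with $\varphi_k=(\psi-|F_k|)/2$, and is chosen so that
$$|\langle g_k,g_i\rangle|\le4^{-k}\quad(i<k),\qquad|g_k(0)|\le2^{-k-2}\min\psi .$$
Then $|F_k|<\psi$ on $b\Om$. Expanding $\|F_k\|_2^2$ shows that $\sum\|g_k\|_2^2<\infty$, and the same expansion shows that $(F_k)$ is a Cauchy sequence in $L^2(\sigma)$. Since $\|\varphi_k\|_2\lesssim\|g_k\|_2\to0$, its limit $f$ satisfies $|f|=\psi$ almost everywhere.

On a bounded Lipschitz domain, harmonic measure and $\sigma$ are mutually absolutely continuous \cite{Da77}. Also, the Poisson integral of a bounded Borel function has that function as its nontangential limit almost everywhere \cite{HW68}. Hence $F_k$ converges boundedly in $\Om$ to the Poisson integral $F$ of $f$. Thus $F$ is holomorphic and $F^*=f$. It is nonconstant because $|F(0)|\le\frac12\min\psi$.
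\end{proof}

\section{Estimates on \texorpdfstring{$\{\phi(x_1,x_2)+\omega(y_1)+\omega(y_2)+\omega(y_3)<x_3\}$}{a convex graph in C3}}

In this section we prove Theorem \ref{t2}. We write $z=x+iy\in\C^3$, $x'=(x_1,x_2)$, $e_3=(0,0,1)$ and $\partial_3=\partial/\partial z_3$.

By a \emph{fan} we mean a triangle in $\R^2$ with a parametrization
$$x'=a+s(b+uv),\qquad0\le s,u\le1,$$
where $b,v\in\R^2$ are independent. Its apex is $a$ and its base is $\{s=1\}$. Let $q_m$ be the piecewise affine function on $[0,1]$ which interpolates $1-u+u^2$ at the points $i/m$. Put
$$m_k=\lceil\exp\exp k^{1/2}\rceil,\qquad\mu_k=k^{-1/8}.$$
The following lemma is proved in the Appendix.

\begin{lemma}\label{phi}
There are a smooth strictly convex function $\phi\ge0$ on $\R^2$, with $\phi(0)=0$ and $|\nabla\phi|\le10^{-2}$ on the unit disc, and a compact set $E\subset\R^2$ of positive area, with the following property. For all large $k$ there are numbers $0<t_k\le d_k\le10^{-4}$, with $d_k\to0$, and a finite family $\mathcal S_k$ of fans in $\{|x'|\le10^{-4}\}$, such that

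(i) the fans in $\mathcal S_k$ cover $E$, have disjoint interiors and diameter at most $d_k$, and $\mu_k\le s\le1-\mu_k$ on $E\cap S$ for each $S\in\mathcal S_k$;

(ii) for each $S\in\mathcal S_k$ there is an affine function $\Lambda_S$, with $|\nabla\Lambda_S|\le10^{-2}$, such that
$$|\phi-\Lambda_S-t_k\,s\,q_{m_k}(u)|\le7t_{k+1}\quad\text{on }S;$$

(iii) $\exp(-e^k)\le t_{k+1}\le t_k/(200m_k^2)$.
\end{lemma}

Fix a Cantor set $Y\subset[0,10^{-4}]$ of positive length. Choose a smooth function $\omega$ on $\R$, with $\omega(0)=\omega'(0)=0$ and $0\le\omega''\le10^{-2}$, such that $\omega''$ vanishes exactly on $Y$ and
\begin{equation}\label{om}
\omega''(y)\le t_{k+1}\quad\text{whenever }\dist(y,Y)\le30d_k .
\end{equation}
For $\omega''$ we may take a sum of bump functions supported in $\R\setminus Y$, with small enough coefficients. Indeed, each bump is subject to only finitely many of the conditions \eqref{om}. The function $\omega$ is strictly convex. Put
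$$H(z)=x_3-\phi(x')-\omega(y_1)-\omega(y_2)-\omega(y_3),$$
$$D=\{|z|<1/2,\ H>0\},\qquad\Sigma_0=\{H=0,\ x'\in E,\ y\in Y^3\}.$$
We equip $\Sigma_0$ with the measure $dx'dy$, which is comparable to surface measure.\\

Let $F:D\to\B^N$ be holomorphic. In what follows, constants do not depend on $F$, $N$ or $k$. By Cauchy's estimates,
\begin{equation}\label{cauchy}
|\partial_3F(z)|\lesssim1/H(z)\qquad(z\in D,\ |z|\le1/10).
\end{equation}
Define
$$\Delta(h)=\|h\,\partial_3F(\cdot+he_3)\|_{L^2(\Sigma_0)} .$$
If $\zeta\in\Sigma_0$ and $h$ lies in the sector $\{|\arg h|<\pi/4,\ |h|<1/20\}$, then $H(\zeta+he_3)\ge|h|/2$. So $\Delta\lesssim1$ in this sector. Moreover $\log\Delta$ is subharmonic there, because $\Delta$ is the norm of a holomorphic map into a Hilbert space.

\begin{lemma}\label{l42}
If $k$ is large and $100t_{k+1}\le h\le t_k$, then
$$\Delta(h)\lesssim\mu_k^{-2}\Big(\sqrt{h/t_k}+\frac1{m_k}\Big)^{\mu_k/10}.$$
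\end{lemma}

\begin{proof}
Write $d=d_k$, $\mu=\mu_k$, $q=q_{m_k}$ and $\epsilon=\sqrt{h/t_k}+1/m_k$. Fix $S\in\mathcal S_k$ and $\eta\in Y^3$, and let
$$\Sigma'=\{\zeta\in\Sigma_0:x'\in S,\ |y-\eta|\le d\}.$$
The set $Y^3$ is covered by $O(d^{-3})$ balls of radius $d$ centred in it. So it suffices to prove
\begin{equation}\label{local}
\int_{\Sigma'}|h\,\partial_3F(\zeta+he_3)|^2\,dx'dy\lesssim|S|\,d^3\mu^{-4}\epsilon^{\mu/5}.
\end{equation}

Let $z^0$ be the point with $x'=a$, $y=\eta$ and $H=0$. Let $w$ be the complex affine function with $\Im w(z^0)=0$ and
$$\Re w=x_3-\Lambda_S(x')-\sum_{i=1}^3\big(\omega(\eta_i)+\omega'(\eta_i)(y_i-\eta_i)\big).$$
We use the coordinates $\tilde z=(z_1-z^0_1,z_2-z_2^0,w)$. The linear part of this change is within $1/10$ of the identity. A point with $x'\in S$ takes the form
$$\tilde z=s\gamma(u)+h'e_3+i\tilde y,\qquad\gamma(u)=\big(b+uv,\,t_kq(u)\big),$$
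where $h'=\Re w-t_ksq(u)$ and $|\gamma(u)|\le2d$. By Lemma \ref{phi}.(ii) and \eqref{om},
\begin{equation}\label{height}
|H-h'|\le10t_{k+1}\le h/10\qquad\text{if }x'\in S,\ |y-\eta|\le30d .
\end{equation}
In particular $|w(z^0)|\le h/10$.

Let $W$ be the set of points with $x'\in S$, $h/2\le h'\le2h$ and $|\tilde y|\le20d$. On $W$ we have $|\tilde z|\le24d$, so $|z-z^0|\le30d$. By \eqref{height}, $H\ge2h/5$ there. Hence $F$ is holomorphic near $W$, and \eqref{cauchy} gives $|h\,\partial F/\partial w|\approx|h\,\partial_3F|\lesssim1$ on $W$.

Let $W'$ be the part of $W$ where $\mu\le s\le1-\mu$ and $|\tilde y|\le10d$. For $\zeta\in\Sigma'$, the disc $\{\zeta+(h+\xi)e_3:|\xi|\le h/10\}$ lies in $W'$, by Lemma \ref{phi}.(i) and \eqref{height}. For fixed $z_1,z_2$, a given point belongs to these discs only for $y_3$ in an interval of length $h/5$. By the sub-mean value inequality, the left side of \eqref{local} is therefore
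$$\lesssim\frac1h\int_{W'}|h\,\partial_3F|^2dV\lesssim\frac{|S|}h\int_{h/2}^{2h}\!\int_\mu^{1-\mu}\!\int_0^1\!\int_{|\tilde y|\le10d}\Big|h\frac{\partial F}{\partial w}\Big|^2d\tilde y\,du\,ds\,dh' .$$
For each $h'$, apply Theorem \ref{cone} below to a constant multiple of $F(\tilde z+h'e_3)$. This gives \eqref{local}.
\end{proof}

\begin{lemma}\label{l43}
As $h_0\to0$, the integral $\int_0^{h_0}\Delta(h)\,dh/h$ tends to $0$, uniformly in $F$ and $N$.
\end{lemma}

\begin{proof}
Put $h_k=100t_{k+1}$ and $A_k=\exp k^{1/4}$. We bound the integral over $[t_{k+1}/A_{k+1},t_k/A_k]$ by the terms of a fixed convergent series. There are two ranges.

{\it Case 1:} $h_k\le h\le t_k/A_k$. By Lemmas \ref{l42} and \ref{phi}.(iii), the integral over this range is
\begin{align*}
&\lesssim\mu_k^{-3}A_k^{-\mu_k/20}+\mu_k^{-2}e^k\,m_k^{-\mu_k/10}\\
&\le k^{3/8}\exp\big(-k^{1/8}/20\big)+k^{1/4}\exp\big(k-k^{-1/8}e^{\sqrt k}/10\big).
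\end{align*}
These numbers are summable.

{\it Case 2:} $t_{k+1}/A_{k+1}\le h\le h_k$. On the segment $[h_k,2h_k]$ we have $h/t_k\le m_k^{-2}$. So Lemma \ref{l42} gives $\Delta\le m_k^{-\mu_k/20}$ on this segment for large $k$. Consider the sector $\{|\arg h|<\pi/4,\ |h|<4h_k\}$ slit along the segment. The harmonic measure of the slit at a point $h\in(0,h_k)$ is at least $c(h/h_k)^2$, as one sees by squaring and applying Hopf's lemma. The two-constants theorem gives, in the present range,
\begin{align*}
\Delta(h)&\lesssim\exp\big(-c\mu_kA_{k+1}^{-2}\log m_k\big)\\
&\le\exp\big(-ck^{-1/8}e^{\sqrt k-2(k+1)^{1/4}}\big).
\end{align*}
The range has logarithmic length $O(k^{1/4})$, so these integrals are summable too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We first show that, for every holomorphic $F:D\to\B^N$, the set
$$Z=\{\zeta\in\Sigma_0:|F(\zeta+he_3)|\to1\text{ as }h\downarrow0\}$$
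has measure zero. The tensor power $F^{\otimes j}$ maps $D$ into a ball, and $|F^{\otimes j}|=|F|^j$. Apply Lemma \ref{l43} to it and integrate in $h$. For $0<h<h_0$ we obtain
$$\big\|\,|F(\cdot+he_3)|^j-|F(\cdot+h_0e_3)|^j\,\big\|_{L^2(Z)}\le\theta(h_0),$$
where $\theta$ is independent of $j$ and $\theta(h_0)\to0$ as $h_0\to0$. Let $h\to0$, and then $j\to\infty$. This gives $|Z|^{1/2}\le\theta(h_0)$, so $|Z|=0$.

Now let $n\ge3$, and write points of $\C^n$ as $(z,z'')$ with $z\in\C^3$. Choose a smooth function $\vartheta$ on $\R$ which vanishes on $(-\infty,1]$, has $\vartheta''>0$ on $(1,\infty)$, and grows faster than linearly. Define
$$\Om=\{(z,z''):-H(z)+|z''|^2+\vartheta(x_3)<0\}.$$
The defining function is smooth and convex, is negative somewhere, and tends to $+\infty$ at infinity. So $\Om$ is a bounded convex domain with smooth boundary.

On a segment in $b\Om$, each convex summand of the defining function would be affine. All the real variables other than $x_3$ would then be constant, and $x_3-\vartheta(x_3)$ would be constant on an interval. This is impossible, so $\Om$ is strictly convex.

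The compact set
$$\Sigma=\{(\zeta+|z''|^2e_3,z''):\zeta\in\Sigma_0,\ |z''|\le1/2\}\subset b\Om$$
has positive surface measure, and $e_3$ is transversal to $b\Om$ along it. Let $F:\Om\to\B^N$ be holomorphic. For each $|z''|\le1/2$, the map $z\mapsto F(z+|z''|^2e_3,z'')$ is holomorphic on $D$. The first step and Fubini's theorem give $|F^*|<1$ almost everywhere on $\Sigma$.

A nonconstant inner function maps $\Om$ into the open unit disc, so (ii) follows. A proper map into a ball would have $|F^*|=1$ almost everywhere. A proper map into a polydisc would have a component with $|F_j^*|=1$ on a subset of $\Sigma$ of positive measure. Both are excluded. Strongly pseudoconvex targets reduce to balls by Theorem \ref{FL}. This proves (i).
\end{proof}

\section{An averaging lemma for tubes over cones}

We now prove the estimate used in Lemma \ref{l42}. The value of a holomorphic function on a ruling of the cone is nearly determined by its values over the vertex. Different rulings see essentially different frequencies there, so few of them can carry much energy at high frequency.

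\begin{theorem}\label{cone}
Let $0<h\le t\le d$ and $0<\mu\le1/2$, and let $m\ge1$ be an integer. Let $\gamma(u)=(b+uv,tq_m(u))\in\R^3$ satisfy $|\gamma(u)|\le2d$ on $[0,1]$. Let $G$ be a $\C^N$-valued map which is holomorphic near
$$\{s\gamma(u)+iy:0\le s,u\le1,\ |y|\le20d\},$$
with $|G|\le1$ and $|h\,\partial_3G|\le1$ on this set. Put $\epsilon=\sqrt{h/t}+1/m$. Then, for $\mu\le s\le1-\mu$,
$$\int_0^1\!\int_{|y|\le10d}|h\,\partial_3G(s\gamma(u)+iy)|^2\,dy\,du\le Cd^3\mu^{-4}\epsilon^{\mu/5},$$
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
We may assume $\epsilon<1$. Put $g=h\,\partial_3G$ and $Q(\zeta)=(\zeta-s)^2-2(\zeta-s)$, and let $\lambda>0$. For $|y|\le10d$, the map $\zeta\mapsto g(\zeta\gamma(u)+iy)$ is holomorphic and bounded by $1$ on the rectangle $0\le\Re\zeta\le1$, $|\Im\zeta|\le2$. On the left side of the rectangle $\Re Q\le3$, and on the other three sides $\Re Q\le-\mu$. Cauchy's formula with the kernel $e^{\lambda Q(\zeta)}/(\zeta-s)$ gives
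\begin{equation}\label{carl}
g(s\gamma(u)+iy)=\int_{-2}^2K(\tau)\,g\big(i(y+\tau\gamma(u))\big)\,d\tau+O(\mu^{-1}e^{-\lambda\mu}),
\end{equation}
where $K(\tau)=e^{\lambda Q(i\tau)}/(2\pi(s-i\tau))$. Since $|K|+|K'|\lesssim\mu^{-2}e^{4\lambda}$, integration by parts gives
\begin{equation}\label{Khat}
\Big|\int_{-2}^2K(\tau)e^{i\tau\theta}d\tau\Big|\lesssim\frac{\mu^{-2}e^{4\lambda}}{1+|\theta|}\qquad(\theta\in\R).
\end{equation}

Let $0\le\chi\le1$ be a smooth function supported in $|y|<20d$, equal to $1$ on $|y|\le15d$, with $|\nabla\chi|\le1/d$. Put $G_0(y)=\chi(y)G(iy)$ and $g_0=-ih\,\partial G_0/\partial y_3$. Then $g_0(y)=g(iy)$ for $|y|\le14d$, so $g_0$ may be used in the integral in \eqref{carl}. As $h\le d$, Plancherel's theorem gives
\begin{equation}\label{energy}
\int_{\R^3}(1+|h\xi_3|^2)\,|\widehat{G_0}(\xi)|^2d\xi\lesssim d^3 .
\end{equation}

The function $\xi\cdot\gamma(u)/(t\xi_3)$ differs from a monic quadratic polynomial in $u$ by at most $m^{-2}$. Hence, for $R\ge1$,
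$$|\{u\in[0,1]:|\xi\cdot\gamma(u)|\le R\}|\lesssim\Big(\frac R{t|\xi_3|}\Big)^{1/2}+\frac1m .$$
Summing over dyadic $R$, we get
$$\int_0^1\frac{du}{(1+|\xi\cdot\gamma(u)|)^2}\lesssim\frac1{(t|\xi_3|)^{1/2}}+\frac1m .$$
By Plancherel's theorem, \eqref{Khat} and \eqref{energy}, the squared $L^2(dy\,du)$ norm of the integral in \eqref{carl} is therefore
$$\lesssim\mu^{-4}e^{8\lambda}\int|\widehat{G_0}(\xi)|^2\Big(\sqrt{h/t}\;|h\xi_3|^{3/2}+\frac{|h\xi_3|^2}m\Big)d\xi\lesssim d^3\mu^{-4}e^{8\lambda}\epsilon .$$
The error term contributes $O(d^3\mu^{-2}e^{-2\lambda\mu})$. Choosing $e^{-10\lambda}=\epsilon$ proves the theorem.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Lemma \ref{phi}. Fix a triangle $T_0\ni0$ of diameter $10^{-4}$ and a large integer $k_0$. All indices below are at least $k_0$. Put
$$M_k=\exp\exp k^{3/5},\qquad\epsilon_k=\exp(-\exp k^{2/3}),\qquad c_k=\exp(-\exp k^{3/4}),$$
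$$r_k=c_k^{\,k^{-1/8}},\qquad t_k=\epsilon_k\sum_{j\ge k}c_j .$$
For $0<\theta<1$ we have $\exp((k+1)^\theta)-\exp(k^\theta)\sim\theta k^{\theta-1}\exp(k^\theta)$. So, if $k_0$ is large,
\begin{equation}\label{par}
200m_k^2\le M_k,\qquad\epsilon_{k+1}M_{k+1}^4\le\epsilon_k,\qquad r_k\le t_{k+1}/c_k\le\epsilon_{k+1},
\end{equation}
and Lemma \ref{phi}.(iii) holds.\\

{\it Step 1: the triangles.} We define \emph{cells}, fans and \emph{facets} of each level $k$. The only cell of level $k_0$ is $T_0$. Call $k$ \emph{special} if $k/k_0\in\{1,2,4,\dots\}$.
\begin{enumerate}
\item[$\bullet$] If $k$ is special, divide each cell of level $k$ into three fans whose common apex is its centroid.
\item[$\bullet$] Otherwise, regard each cell of level $k$ as a single fan, with the apex inherited from the previous level.
\end{enumerate}
These fans form $\mathcal S_k$. Cut each fan along the segments $u=i/m_k$ into $m_k$ triangles, the facets of level $k$. A facet has the same apex as its fan. Shrink each facet $R$ about its centroid by the factor $1-2^{-k}$. The resulting triangles $R^*$, with the images of the apexes, are the cells of level $k+1$.

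Let $d_k$ be the largest diameter of a cell of level $k$. It never increases, and $d_{k+1}\le\frac23d_k$ for special $k$, so $d_k\to0$. A facet of level $k$ has area, and hence width, at least $|T_0|\prod_{j\le k}(6m_j)^{-1}$. For large $k_0$ this exceeds $2^{k+2}/M_k$. In particular $t_k\le d_k$ and
\begin{equation}\label{margin}
\dist(R^*,\partial R)\ge1/M_k .
\end{equation}

Let $s_k$ be the coordinate $s$ on the fans of level $k$. It is continuous on each cell. Let $E$ be the set of points which lie in a cell of every level and satisfy $2\mu_k\le s_k\le1-2\mu_k$ for every special $k$. Then $E$ is compact, and for large $k_0$
$$\frac{|T_0\setminus E|}{|T_0|}\le\sum_k2^{1-k}+\sum_{k\text{ special}}8\mu_k<1 .$$
If $k+1$ is not special, then $s_k=(1-2^{-k})s_{k+1}+\frac23\,2^{-k}$ on the cells of level $k+1$. Hence $|s_k-s_{k'}|\le2^{1-k'}\le\mu_{k'}$ on $E$, where $k'$ is the last special index not exceeding $k$. This proves (i).\\

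{\it Step 2: the affine functions.} On a cell $T$ of level $k$, define $\psi_T=s\,q_{m_k}(u)$ on each of its fans. On a facet $R\subset T$, this function agrees with an affine function $\lambda_R$. We claim that $|\lambda_R|\le2$ on $T$, and that for facets $R,R'\subset T$ and a vertex $x$ of $R$,
\begin{equation}\label{vert}
\lambda_R(x)=\lambda_{R'}(x)\ \text{ if }x\in R',\qquad\lambda_R(x)-\lambda_{R'}(x)\ge m_k^{-2}\ \text{ otherwise.}
\end{equation}
Both functions vanish at the apex. Let $R'$ correspond to $u'\le u\le u''$. On the base $[v_0,v_1]$ of its fan,
$$\lambda_{R'}=1-u+u^2-(u-u')(u-u'').$$
This gives \eqref{vert} when $x$ lies on that base. It also shows that $\lambda_{R'}(v_0)$ and $\lambda_{R'}(v_1)$ lie in $[0,1]$ and have sum at least $1$. This settles the case where $k$ is not special.

If $k$ is special, $\lambda_{R'}$ vanishes at the centroid. So $-2\le\lambda_{R'}(v_2)\le-1$ at the third corner $v_2$ of $T$. The remaining vertices have the form $x=(1-u)v_i+uv_2$, with $i\in\{0,1\}$ and $u\ge1/m_k$. There $\lambda_{R'}(x)\le1-2u$ and $\lambda_R(x)\ge1-u$. The claim follows.

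The lower bound on widths now gives $|\nabla\lambda_R|\le M_k$, so $|\lambda_R|\le2M_k$ on $T_0$. For a facet $R$ of level $k$, let $R_j$ be the facet of level $j\le k$ containing it, and put
$$L_R=\sum_{j\le k}\epsilon_j\lambda_{R_j}.$$
We prove by induction that, for facets $R,R'$ of level $k$,
\begin{equation}\label{gap}
L_R-L_{R'}\ge\epsilon_kM_k^{-1}\dist(\cdot,R')\quad\text{on }R .
\end{equation}
The right side is convex, so it suffices to check the vertices of $R$. If $R$ and $R'$ lie in one cell, use \eqref{vert}. Otherwise, the induction hypothesis, \eqref{margin} and \eqref{par} give
$$L_R-L_{R'}\ge\epsilon_{k-1}M_{k-1}^{-2}-4\epsilon_kM_k\ge\epsilon_k\quad\text{on }R .$$

{\it Step 3: the function $\phi$.} Define convex functions on $\R^2$ by
$$P_k=\max_R\big(L_R+r_k\dist(\cdot,R)^2\big),$$
where $R$ runs over the facets of level $k$. For large $k_0$ they satisfy $|P_k(x)|\le1+|x|^2$ and are $1$-Lipschitz on $\{|x|\le2\}$. On a facet $R$ of level $k$,
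\begin{equation}\label{P}
P_k=L_R,\qquad|P_j-L_R|\le5\epsilon_{k+1}\quad(j>k).
\end{equation}
The first relation follows from \eqref{gap} and $r_k\le\epsilon_k/M_k$. For the second, let $R''$ be a facet of level $j>k$, and put $R'=R''_k$. The function $\lambda_{R''_{k+1}}$ is bounded by $2$ on $(R')^*$, hence by $3$ on $R'$. The later terms of $L_{R''}$ have sum at most $\epsilon_{k+1}$ in modulus on $T_0$. Therefore
$$|L_{R''}-L_{R'}|\le4\epsilon_{k+1}+\epsilon_{k+1}M_{k+1}\dist(\cdot,R')\quad\text{on }T_0 .$$
By \eqref{gap} and \eqref{par}, $L_{R''}\le L_R+4\epsilon_{k+1}$ on $R$. If $R'=R$, we also have $L_{R''}\ge L_R-4\epsilon_{k+1}$ on $R$. Since $r_j\le\epsilon_{k+1}$, this proves \eqref{P}.

Let $\chi_j$ be a standard nonnegative radial mollifier of radius $r_j$, and put
$$\phi_0=\sum_jc_j\,P_j*\chi_j,\qquad\phi(x)=\phi_0(x)-\phi_0(0)-\nabla\phi_0(0)\cdot x .$$
The function $\phi$ is convex and nonnegative. It is smooth because $\sum_jc_jr_j^{-l}<\infty$ for every $l$. Its gradient on the unit disc has length at most $2\sum_jc_j\le10^{-2}$.

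Let $T$ be a cell of level $k$. For $j<k$, the function $P_j*\chi_j$ is affine on $T$, by \eqref{margin} and \eqref{P}. On $T$, the function $P_k$ is the sum of an affine function and $\epsilon_k\psi_T$. Moreover, on $T$,
$$|P_k*\chi_k-P_k|\le r_k,\qquad|P_j*\chi_j-P_k|\le6\epsilon_{k+1}\quad(j>k).$$
Hence $\phi-t_k\psi_T$ differs on $T$ from an affine function, of slope at most $2\sum_jc_j$, by at most
$$c_kr_k+6\epsilon_{k+1}\sum_{j>k}c_j\le7t_{k+1}.$$
This proves (ii).\\

{\it Step 4: strict convexity.} Suppose that $\phi$ is affine on a segment $I$, and fix $k$. Then $P_k*\chi_k$ is affine on $I$, so $P_k$ is affine on some translate $[x,\tilde x]$ of $I$. Choose $R$ attaining the maximum in the definition of $P_k$ at the midpoint. The convex function $L_R+r_k\dist(\cdot,R)^2$ lies below $P_k$ and touches it at the midpoint, so the two agree on $[x,\tilde x]$. Thus $\dist(\cdot,R)^2$ is affine there.

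Let $\pi$ be the nearest point projection onto $R$. The parallelogram law gives $x-\pi x=\tilde x-\pi\tilde x$. Therefore $I$ has length $|\pi x-\pi\tilde x|\le d_k$. Since $d_k\to0$, the segment $I$ is a point. This completes the proof of Lemma \ref{phi}.\hfill$\Box$

\begin{thebibliography}{GLPS88}

\bibitem[Ai93]{Ai93} L. Aizenberg, \emph{Carleman's Formulas in Complex Analysis}, Kluwer, Dordrecht, 1993.

\bibitem[Al82]{Al82} A. B. Aleksandrov, The existence of inner functions in a ball, \emph{Mat. Sb.} {\bf 118} (1982), 147--163.

\bibitem[Al84]{Al84} A. B. Aleksandrov, Inner functions on compact spaces, \emph{Funct. Anal. Appl.} {\bf 18} (1984), 87--98.

\bibitem[Da77]{Da77} B. E. J. Dahlberg, Estimates of harmonic measure, \emph{Arch. Rational Mech. Anal.} {\bf 65} (1977), 275--288.

\bibitem[Fo86]{Fo86} F. Forstneri\v c, Embedding strictly pseudoconvex domains into balls, \emph{Trans. Amer. Math. Soc.} {\bf 295} (1986), 347--368.

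\bibitem[Fo93]{Fo93} F. Forstneri\v c, Proper holomorphic mappings: a survey, in \emph{Several Complex Variables (Stockholm, 1987/1988)}, Math. Notes 38, Princeton Univ. Press, 1993, 297--363.

\bibitem[Fr91]{Fr91} S. Frankel, Applications of affine geometry to geometric function theory in several complex variables I, \emph{Proc. Sympos. Pure Math.} {\bf 52}, Part 2 (1991), 183--208.

\bibitem[GLPS88]{GLPS88} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} {\bf 76} (1988), 110--125.

\bibitem[HS82]{HS82} M. Hakim and N. Sibony, Fonctions holomorphes born\'ees sur la boule unit\'e de $\C^n$, \emph{Invent. Math.} {\bf 67} (1982), 213--222.

\bibitem[HW68]{HW68} R. A. Hunt and R. L. Wheeden, On the boundary values of harmonic functions, \emph{Trans. Amer. Math. Soc.} {\bf 132} (1968), 307--322.

\bibitem[Jo83]{Jo83} P. W. Jones, $L^\infty$ estimates for the $\bar\partial$ problem in a half-plane, \emph{Acta Math.} {\bf 150} (1983), 137--152.

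\bibitem[Lo82]{Lo82} E. L\o w, A construction of inner functions on the unit ball in $\C^p$, \emph{Invent. Math.} {\bf 67} (1982), 223--229.

\bibitem[Lo84]{Lo84} E. L\o w, Inner functions and boundary values in $H^\infty(\Om)$ and $A(\Om)$ in smoothly bounded pseudoconvex domains, \emph{Math. Z.} {\bf 185} (1984), 191--210.

\bibitem[Lo85]{Lo85} E. L\o w, Embeddings and proper holomorphic maps of strictly pseudoconvex domains into polydiscs and balls, \emph{Math. Z.} {\bf 190} (1985), 401--410.

\bibitem[Mi11]{Mi11} B. Min, Inner functions on a general type of domains, arXiv:1103.0590.

\bibitem[No08]{No08} A. Noell, Peak points for pseudoconvex domains: a survey, \emph{J. Geom. Anal.} {\bf 18} (2008), 1058--1087.

\bibitem[NS90]{NS90} A. Noell and B. Stens\o nes, Proper holomorphic maps from weakly pseudoconvex domains, \emph{Duke Math. J.} {\bf 60} (1990), 363--388.

\bibitem[PF26]{PF26} \emph{Peak functions on finite type domains}, preprint, arXiv:2612.25534.

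\bibitem[Si86]{Si86} N. Sibony, Sur le plongement des domaines faiblement pseudoconvexes dans des domaines convexes, \emph{Math. Ann.} {\bf 273} (1986), 209--214.

\end{thebibliography}

\end{document}
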